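\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\cP}{\mathcal P}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pol}{\operatorname{Pol}}

\begin{document}

\title[Anosov actions with constant exponents]{Classification of higher rank Anosov actions with constant Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth $\ZZ^k$ action on an \emph{arbitrary} closed manifold is smoothly conjugate to an affine action on an infranilmanifold, provided that it has no continuous rank one factor and contains one Anosov diffeomorphism whose periodic points all have the same Lyapunov exponents. For totally Anosov actions the assumption on factors is not needed. Negatively proportional exponents, resonances and Jordan blocks are all allowed. The main tool is a regularity theorem for continuous invariant sections, proved by an induction over the conformal layers of a coarse Lyapunov leaf.
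\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every known Anosov diffeomorphism is topologically conjugate to an affine map of an infranilmanifold. Whether other examples exist is an old question, settled only under extra hypotheses such as the pinching condition of Brin and Manning \cite{BM}. The conjugacy is rarely smooth, since the eigenvalues at a periodic point can be changed by a small perturbation. Katok and Spatzier \cite{KatSp} found that this flexibility disappears for irreducible groups of commuting algebraic Anosov maps. The global form of this phenomenon is still conjectural.

\medskip
\noindent\textbf{Katok--Spatzier conjecture.} \emph{A smooth Anosov $\ZZ^k$ action, $k\ge2$, which has no rank one factor is $C^\infty$ conjugate to an affine action on an infranilmanifold.}
\medskip

When the manifold is known to be an infranilmanifold, this is a theorem of Rodriguez Hertz and Wang \cite{RHW}, which extends work of Fisher, Kalinin and Spatzier \cite{FKS}. On general manifolds there are two groups of results.

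\begin{itemize}
\item \emph{Results for totally non-symplectic (TNS) actions}, that is, actions without negatively proportional Lyapunov exponents. Kalinin and Sadovskaya \cite{KS06,KS07} classified such actions under conformality or pinching, together with joint integrability or absence of resonances. Damjanovi\'c and Xu \cite{DX} proved that the derivative of every TNS totally Anosov action has a block triangular \emph{standard form} with constant exponents. They deduced the classification under any one of three further assumptions: pairwise joint integrability, absence of resonances, or Lyapunov pinching.
\item \emph{Results for actions without Jordan blocks.} Following Kalinin and Spatzier \cite{KalSp}, Spatzier and Vinhage \cite{SV} classified totally Cartan actions, whose coarse Lyapunov foliations are one dimensional. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} treat higher dimensional foliations when the derivative is conformal on each Oseledets space. In the recent classification of volume preserving Anosov actions of higher rank lattices by Lee and Maldonado \cite{LM}, a similar structure comes from cocycle superrigidity.
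\end{itemize}

The work closest to ours is \cite{DX}. We show that constancy of the exponents of a single element is all that the classification needs, apart from irreducibility. The TNS condition and the three further assumptions are not used. The terms below are defined in section \ref{sec:setting}.

\begin{maintheorem}\label{thm:main}
Let $\al$ be a $C^\infty$ action of $\ZZ^k$, $k\ge 2$, on a closed connected manifold. Suppose that some element of $\al$ is an Anosov diffeomorphism with constant exponents. If $\al$ has no continuous rank one factor, or if $\al$ is totally Anosov, then $\al$ is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{maintheorem}

We assume no invariant volume or geometric structure, no transitivity and no rate of mixing. For an example outside both groups above, let $b\mapsto A(b)$ be a $\ZZ^2$ action on $\TT^3$ by automorphisms which are hyperbolic for $b\neq0$, and let $\ell:\ZZ^2\to\ZZ$ be a nonzero homomorphism. The action
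\[
b\cdot(x,y,z)=\big(A(b)x,\ A(b)(y+\ell(b)x),\ A(b)^{-1}z\big)
\]
on $\TT^9$ satisfies the hypotheses of Theorem \ref{thm:main}. It has both opposite exponents and Jordan blocks.

The hypothesis on exponents can be exchanged for one which concerns only the elements near the Weyl chamber walls.

\begin{maintheorem}\label{thm:equiv}
Let $\al$ be a $C^\infty$ action of $\ZZ^k$, $k\ge2$, on a closed connected manifold, with a transitive Anosov element $f$. Suppose that $\al$ has no continuous rank one factor or is totally Anosov. The following are equivalent:
\begin{enumerate}
\item $\al$ is $C^\infty$ conjugate to an affine action on an infranilmanifold;
\item $f$ has constant exponents;
\item $\al$ has distal walls.
\end{enumerate}
\end{maintheorem}

The three classification theorems of \cite{DX} are contained in the following special case.

\begin{maincoro}\label{cor:tns}
Every TNS totally Anosov action, in the sense of \cite{DX}, is $C^\infty$ conjugate to an affine action on an infranilmanifold.
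\end{maincoro}

The method of \cite{KatSp} produces symmetries of a coarse Lyapunov leaf as limits of elements near the corresponding wall. With Jordan blocks these elements are unbounded on the leaf, and the limits do not exist. They are, however, isometric on each layer of a triangular system of coordinates. We show that a continuous invariant section is polynomial along the bottom layer. Its coefficients are then functions of the remaining variables, and the argument can be repeated for them. In this way every continuous invariant section turns out to be smooth. This gives a smooth invariant connection, and we finish with the theorem of Benoist and Labourie \cite{BL}, as in \cite{KS07,DX}. Filtering a leaf by isometric layers is familiar from measure rigidity for linear actions \cite{KK}, and the coordinates come from the theory of non-stationary normal forms \cite{GK,KS16}.

Our results fall short of the conjecture in two ways. The factors we exclude are continuous, not only smooth. Also, without TNS we do not prove that the exponents are constant, even for totally Anosov actions. For actions with one Anosov element there is a reason for the second limitation. We show in Appendix \ref{app} that removing the hypothesis on exponents from Theorem \ref{thm:main} would settle an old question about a single Anosov diffeomorphism.

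\section{Setting and statements}\label{sec:setting}

\subsection{Anosov actions and their affine models}
Throughout, $M$ is a closed connected manifold, $\al$ is an action of $\ZZ^k$ on $M$ with $k\geq 2$, and smooth means $C^\infty$. We assume that $\al$ is smooth and that $f=\al(a_0)$ is Anosov for some $a_0$. As in \cite{DX}, $\al$ is \emph{totally Anosov} if $\al(b)$ is Anosov for every $b\ne0$. Each $\al(b)$ permutes the finite set of fixed points of $f^n$, so periodic points of $f$ have finite $\al$-orbits.

An infranilmanifold is a manifold finitely covered by a compact nilmanifold $N/\Gamma$. An action on it is \emph{affine} if each element lifts to the composition of an automorphism and a translation of $N$.

\subsection{Exponents and irreducibility conditions}

\begin{definition}
The diffeomorphism $f$ has \emph{constant exponents} if the list of numbers $\frac1n\log|\mu|$, where $\mu$ runs with multiplicity over the eigenvalues of $D_pf^n$, is the same for all periodic points $p=f^n(p)$.
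\end{definition}

\begin{definition}
A \emph{continuous rank one factor} of $\al$ is a topological factor with more than one point on which a subgroup of rank $k-1$ acts trivially. Thus $\al$ has no such factor exactly when every continuous function invariant under a subgroup of rank $k-1$ is constant.
\end{definition}

\begin{definition}
The action has \emph{distal walls} if $TM$ has a continuous invariant flag of subbundles such that each successive quotient $Q$ carries a continuous Euclidean metric and a nonzero linear functional $\chi$ on $\RR^k$ with the following properties. The maps induced by $D\al(b)$ on $Q$ are uniformly bounded over all $b\in\ZZ^k$ with $|\chi(b)|\le1$, and they are isometries when $\chi(b)=0$.
\end{definition}

For example, the product action of $k$ arbitrary Anosov diffeomorphisms has distal walls.

\subsection{Standard form and regularity of invariant sections}
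An \emph{$\al$-bundle} is a continuous vector bundle $B$ over $M$ with a lift of $\al$ to an action by vector bundle automorphisms. It is \emph{smooth} if both the bundle and the lift are smooth. Borrowing the term from \cite{DX}, we say that $B$ is in \emph{standard form} if it has an invariant flag of subbundles, with a Euclidean metric on each successive quotient, such that $\al(b)$ acts on the $j$-th quotient as $e^{w_j(b)}$ times an isometry. Here the $w_j$ are linear functionals, independent of the point, called the \emph{weights} of $B$. The flag and the metrics are assumed continuous. If they and the $\al$-bundle are H\"older, we speak of a H\"older standard form.

\begin{prop}\label{prop:standard}
If $f$ has constant exponents, then $f$ is transitive and $TM$ is in H\"older standard form. Every weight $\lambda$ of $TM$ satisfies $\lambda(a_0)\ne0$.
\end{prop}

For a weight $\lambda$ of $TM$, the group $\lambda(\ZZ^k)\subset\RR$ is either infinite cyclic or dense. We only need irreducibility in the following form.

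\begin{itemize}
\item[(I)] \emph{If $\lambda$ is a weight of $TM$ and $\lambda(\ZZ^k)$ is cyclic, then every continuous function invariant under $\ker\lambda\cap\ZZ^k$ is constant.}
\end{itemize}

\begin{maintheorem}\label{thm:reg}
Suppose that $f$ has constant exponents and that \textup{(I)} holds. Let $B$ be a smooth $\al$-bundle in H\"older standard form. Then every continuous $\al$-invariant section of $B$ is smooth.
\end{maintheorem}

\subsection{Global rigidity}

\begin{maintheorem}\label{thm:rigid}
If $f$ has constant exponents and \textup{(I)} holds, then $\al$ is smoothly conjugate to an affine action on an infranilmanifold.
\end{maintheorem}

The results of the introduction follow quickly.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\lambda(\ZZ^k)$ is cyclic, then $\ker\lambda\cap\ZZ^k$ has rank $k-1\ge1$. So (I) holds when there is no continuous rank one factor. The elements of this kernel have a zero Lyapunov exponent and are not Anosov. So (I) is vacuous for totally Anosov actions. Now apply Theorem \ref{thm:rigid}.
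\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Affine maps have constant exponents, so (1) and (2) are equivalent by Theorem \ref{thm:main}. Proposition \ref{prop:standard} shows that (2) implies (3).

Assume (3). Fix a quotient $Q$ with its functional $\chi$, and an index $i$. Let $s_n(x)$ be the logarithm of the $i$-th singular value of $Df^n$ on $Q_x$. Since $\al(b)$ commutes with $f$, there is a constant $C$, independent of $n$, with
\[
|s_n\circ\al(b)-s_n|\le C\ \text{ if }|\chi(b)|\le1,\qquad s_n\circ\al(b)=s_n\ \text{ if }\chi(b)=0 .
\]
If $\chi(\ZZ^k)$ is cyclic, then $\al$ is not totally Anosov. Hence it has no continuous rank one factor, and $s_n$ is constant.

Suppose $\chi(\ZZ^k)$ is dense and let $p$ be periodic. The stabilizer of $p$ has finite index, so its image under $\chi$ is dense. Every point of the $\al$-orbit of $p$ is therefore $\al(b)p$ for some $b$ with $|\chi(b)|\le1$. Thus $s_n$ has oscillation at most $C$ on each periodic orbit. The transitive Anosov map $f$ has $\epsilon$-dense periodic orbits for every $\epsilon>0$, so $s_n$ has oscillation at most $C$ on $M$.

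In both cases the exponent $\lim s_n(p)/n$ does not depend on the periodic point $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tns}]
By \cite[Theorem 2]{DX}, the derivative is in standard form on a finite cover, after restriction to a finite index subgroup. Hence every nontrivial element has constant exponents, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Preliminaries}

\subsection{Cocycles with constant exponents}
We use two results on cocycles over a transitive smooth Anosov diffeomorphism $f$.

\begin{theorem}[DeWitt--Gogolev \cite{DG}]\label{thm:DG}
If $f$ has constant exponents, with distinct values $\nu_1<\dots<\nu_r$, then there is a dominated splitting $TM=G_1\oplus\dots\oplus G_r$ such that all periodic exponents on $G_i$ equal $\nu_i$.
\end{theorem}

The theorem is proved there for H\"older cocycles over subshifts of finite type, and it applies to $Df$ through a Markov partition. The bundles of a dominated splitting of a smooth diffeomorphism are H\"older.

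\begin{theorem}[Kalinin--Sadovskaya {\cite[Section 3]{KS13}}]\label{thm:KS}
Suppose that all periodic exponents of a H\"older linear cocycle over $f$ equal $\nu$. Then the cocycle preserves a H\"older flag, and it acts on each successive quotient as $e^\nu$ times an isometry of a H\"older Euclidean metric.
\end{theorem}

In \cite{KS13} the conformal factor is a H\"older function. Liv\v sic's theorem makes it constant under our hypothesis.

\subsection{Holonomies}
A cocycle as in Theorem \ref{thm:KS} is fiber bunched. So it has \emph{holonomies} $H_{xy}$ between the fibers over two points of one stable or unstable leaf. They are equivariant and locally H\"older close to the identity \cite[Proposition 4.2]{KS13}. Closeness to the identity is measured in a fixed finite family of H\"older trivializations.

\begin{lemma}\label{lem:hol}
Let $A$ be a H\"older cocycle over a diffeomorphism $g$ of $M$ which satisfies the conclusion of Theorem \ref{thm:KS}. Suppose that $d(g^nx,g^ny)\to0$ exponentially. There is at most one linear map $L$ from the fiber at $x$ to the fiber at $y$ such that $A^n_yL(A^n_x)^{-1}$ approaches the identity exponentially. Such a map preserves the flag and is isometric on the quotients.
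\end{lemma}

\begin{proof}
By H\"older continuity there are maps $L_n$ between the fibers at $g^nx$ and $g^ny$, exponentially close to the identity, which preserve the flag and the quotient metrics. The maps $e^{-n\nu}A^n$ and their inverses grow at most polynomially. Hence $L=\lim (A^n_y)^{-1}L_nA^n_x$. Each term of this sequence preserves the flag and the quotient metrics.
\end{proof}

\subsection{Two regularity theorems}
A function is \emph{uniformly smooth} along a foliation if its leafwise derivatives of all orders exist and are continuous on the manifold. The term has the analogous meaning for leaves.

\begin{theorem}[Journ\'e \cite{Jo}]\label{thm:J}
A function which is uniformly smooth along each of two complementary transverse foliations with uniformly smooth leaves is smooth, with bounds depending only on the leafwise bounds and on the foliations.
\end{theorem}

\begin{theorem}[Benoist--Labourie \cite{BL}]\label{thm:BL}
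A transitive Anosov diffeomorphism which has smooth stable and unstable distributions and preserves a smooth connection is smoothly conjugate to a hyperbolic affine map of an infranilmanifold.
\end{theorem}

\section{Standard form for the derivative cocycle}

\subsection{Proof of Proposition \ref{prop:standard}}
Let $J^u$ be the sum of the positive exponents of $f$, and let $-J^s$ be the sum of the negative ones. Periodic measures are dense among the invariant measures of a basic set $\Lambda$. So the pressure on $\Lambda$ of minus the logarithm of the unstable Jacobian is $h_{\rm top}(f|_\Lambda)-J^u$. By \cite[Chapter 4]{Bo}, $h_{\rm top}(f|_\Lambda)\le J^u$, with equality exactly for attractors. Likewise $h_{\rm top}(f|_\Lambda)\le J^s$, with equality exactly for repellers. Both attractors and repellers exist, so $J^u=J^s$ and every attractor is a repeller. Such a basic set contains its stable and unstable manifolds. It is therefore open, and equals $M$. Hence $f$ is transitive.

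Let $E$ be one of the bundles $G_i$ of Theorem \ref{thm:DG}. It is characterized by growth rates under $f$, so it is $\al$-invariant. Theorem \ref{thm:KS} gives an $f$-invariant flag in $E$. We have to find one which is invariant under the whole action.

By the uniqueness in Lemma \ref{lem:hol}, each $D\al(b)$ intertwines the holonomies of $Df|_E$. For a path $\gamma$ made of finitely many stable and unstable legs, let $H_\gamma$ be the composition of the holonomies along it. Fix $p\in M$ and put
\[
G=\{H_\gamma\circ D_p\al(b):\ b\in\ZZ^k,\ \gamma\text{ goes from }\al(b)p\text{ to }p\}\subset GL(E_p).
\]
This is a group. The elements with $b=0$ form a normal subgroup $G_0$, and $G/G_0$ is a quotient of $\ZZ^k$. By Lemma \ref{lem:hol}, $G_0$ preserves a flag in $E_p$ and acts orthogonally on its quotients.

Take a composition series of the $G$-module $E_p$, and let $V$ be one of its irreducible quotients. Since $G_0$ is normal, $V$ is a direct sum of irreducible $G_0$-modules. By the Jordan--H\"older theorem each of them is orthogonal. So $G_0$ is bounded on $V$.

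Let $g\in G$, and let $r$ be the modulus of an eigenvalue of $g$ on $V$. The subspace
\[
\{v\in V:\ \sup_{n\in\ZZ}r^{-n}|g^nv|<\infty\}
\]
is nonzero. It is $G$-invariant, because $g^nh\in G_0hg^n$ for $h\in G$. Hence it is all of $V$. So the map $\bar g=|\det g|_V|^{-1/\dim V}g|_V$ has bounded powers.

Choose $g_1,\dots,g_k\in G$ corresponding to a basis of $\ZZ^k$. Every element of $G$ lies in a coset $G_0g_1^{n_1}\cdots g_k^{n_k}$. Thus $\{\bar g:g\in G\}$ is a bounded group, and it preserves a Euclidean metric on $V$. The group $G$ acts by similarities of this metric. The ratio is a character which is trivial on $G_0$, so it has the form $e^{\lambda(b)}$ with $\lambda$ linear.

Transport the composition series and these metrics from $p$ to all of $M$ by the maps $H_\gamma$. The result does not depend on $\gamma$, by $G_0$-invariance. It is H\"older, by the local product structure and the H\"older estimate for holonomies. By $G$-invariance it is a standard form for $E$. Finally $\lambda(a_0)$ is a Lyapunov exponent of $f$, so it is nonzero. \qed

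\subsection{Weight spaces and coarse Lyapunov foliations}
Duals, tensor products and extensions of bundles in standard form are again in standard form. So are symmetric powers.

\begin{lemma}\label{lem:split}
A bundle $B$ in standard form has a unique continuous invariant splitting $B=\bigoplus_wB_w$ such that $B_w$ is in standard form with the single weight $w$. If the standard form of $B$ is H\"older, so are those of the $B_w$. There is $C$ such that
\begin{equation}\label{eq:growth}
C^{-1}(1+|b|)^{-C}e^{w(b)}|v|\le|\al(b)v|\le C(1+|b|)^{C}e^{w(b)}|v|,\qquad v\in B_w .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that two consecutive quotients of the flag have weights $w\ne w'$. Choose $b$ with $w(b)\ne w'(b)$. Either $\al(b)$ or its inverse contracts the affine space of continuous splittings of this two step extension. The fixed point is $\al$-invariant by uniqueness. It is given by a geometric series, so it is H\"older, possibly with a smaller exponent, when the data are H\"older. The two quotients can therefore be interchanged in the flag.

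Moving all quotients of weight $w$ to the bottom of the flag produces $B_w$. The estimate holds because $e^{-w(b)}\al(b)$ is a block triangular cocycle on $B_w$ with orthogonal diagonal blocks. It implies that the sum of the $B_w$ is direct and that the splitting is unique.
\end{proof}

From now on, except in the appendix, $f$ has constant exponents and (I) holds. We write $TM=\bigoplus E_\lambda$. By \eqref{eq:growth}, $\al(b)$ is Anosov whenever no weight of $TM$ vanishes at $b$. For a weight $\chi$, the \emph{coarse Lyapunov distribution} $E^\chi$ is the sum of the $E_\lambda$ with $\lambda$ a positive multiple of $\chi$. It is an intersection of stable distributions of Anosov elements. Every such intersection is tangent to an invariant foliation with uniformly smooth leaves \cite[Section 2.2]{KalSp}. We denote the foliation tangent to $E^\chi$ by $W^\chi$.

\section{Triangular coordinates on a coarse Lyapunov leaf}\label{sec:nf}

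Fix $W=W^\chi$ and a smooth $\al$-bundle $B$ in H\"older standard form. For linear functionals, write $\omega'\prec\omega$ if $\omega-\omega'$ is a positive multiple of $\chi$, and write $\omega'\preceq\omega$ if equality is also allowed.

The next proposition is a version of the normal form theorems of \cite{GK,KS16}. We prove it because we need it for the bundle $B$ as well, and with conformal diagonal blocks.

\begin{prop}\label{prop:nf}
At each $x\in M$ there is a nonempty class of \emph{admissible charts} $(z^x,\eta^x)$. Here
\[
z^x=(z^x_1,\dots,z^x_q):W(x)\to\RR^{m_1}\times\dots\times\RR^{m_q}
\]
is a smooth diffeomorphism with $z^x(x)=0$, and
\[
\eta^x=(\eta^x_1,\dots,\eta^x_p):B|_{W(x)}\to\RR^{l_1}\times\dots\times\RR^{l_p}
\]
is a smooth map which is a linear isomorphism on each fiber. They have the following properties.
\begin{enumerate}
\item Near any point of $M$, admissible charts can be chosen to depend continuously on $x$, in the $C^\infty$ topology on compact sets.
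\item For $b\in\ZZ^k$, $y\in W(\al(b)x)$, and any admissible charts at $x$ and $y$,
\begin{align}
z_i^y\circ\al(b)&=e^{\lambda_i(b)}O_iz_i^x+P_i(z^x_1,\dots,z^x_{i-1}),\label{eq:z}\\
\eta_j^y\circ\al(b)&=e^{w_j(b)}O'_j\eta_j^x+\sum_{j'<j}Q_{jj'}(z^x)\,\eta^x_{j'} .\label{eq:eta}
\end{align}
The $\lambda_i$ are weights of $E^\chi$ and the $w_j$ are weights of $B$. The $O_i,O_j'$ are orthogonal matrices and the $P_i,Q_{jj'}$ are polynomials. These matrices and polynomials depend on $b$ and on the two charts, but the degrees are bounded by a single constant.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: sections of finite growth.}
Let $F$ be either the trivial line bundle or $B^*$. Let $J^N$ be the continuous bundle of $N$-jets, along $W$, of sections of $F$. It is filtered by the order of vanishing, with quotients $\operatorname{Sym}^r(E^\chi)^*\otimes F$. So Lemma \ref{lem:split} splits it as $\bigoplus J^N_\omega$. We index the summands so that \emph{pullback} by $\al(b)$ multiplies lengths in $J^N_\omega$ by $e^{\omega(b)}$, up to polynomial factors. Each $\omega$ is then a sum of weights of $E^\chi$, plus a weight of $B$ if $F=B^*$.

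Fix $b_0$ with $\chi(b_0)<0$ and put $g=\al(b_0)$. For each $t$, only finitely many $\omega$ satisfy $-\omega(b_0)\le t$. For these, $J^N_\omega$ does not depend on $N$ once $N$ is large.

There are $\delta,\tau>0$ with the following properties. All leafwise derivatives of $g^n$ of positive order are $O(e^{-\delta n})$. All leafwise derivatives of the pullback cocycle of $g^n$ on $F$, including the one of order zero, are $O(e^{\tau n})$. Only the implied constants depend on the order. By Taylor's formula and the chain rule, if a section $\sigma$ on the unit ball around $g^nx$ has zero $N$-jet at $g^nx$, then
\begin{equation}\label{eq:pull}
\|(g^n)^*\sigma\|_{C^r(W_R(x))}\le C_{N,r,R}\,e^{(\tau-(N+1)\delta)n}\|\sigma\|_{C^{r+N+1}}
\end{equation}
for $n\geq n_0(R)$. Here $W_R(x)$ is the ball of radius $R$ in the leaf.

For $u\in J^N(x)$ choose a section $\sigma(u)$ on $W_1(x)$ with $N$-jet $u$, linearly in $u$ and continuously in $x$ in the $C^\infty$ topology. Let $u\in J^N_\omega(x)$ with $(N+1)\delta>\tau-\omega(b_0)$, and put $u_n=(g^{-n})^*u$. Apply \eqref{eq:pull} to $g^*\sigma(u_{n+1})-\sigma(u_n)$. It follows that
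\[
\lim_{n\to\infty}(g^n)^*\sigma(u_n)
\]
exists in the $C^\infty$ topology on compact subsets of $W(x)$, uniformly in $x$. The limit has $N$-jet $u$. Let $\cP_\omega(x)$ be the space of these limits. It depends continuously on $x$, and $g^*\cP_\omega(gx)=\cP_\omega(x)$.

Let $\chi(b)<0$. Say that a smooth section $\varphi$ over $W(x)$ has \emph{$b$-growth at most $t$} if, for all $r,R$ and $\epsilon>0$,
\[
\|\al(-nb)^*\varphi\|_{C^r(W_R(\al(nb)x))}=O(e^{(t+\epsilon)n}).
\]
This condition depends only on the leaf, not on the point $x$. It implies that the jets of $\varphi$ at $x$ have components only in those $J^N_\omega$ with $-\omega(b)\le t$.

The elements of $\cP_\omega(x)$ have $b_0$-growth at most $-\omega(b_0)$. By \eqref{eq:pull}, a section of $b_0$-growth at most $t$ is determined by its $N$-jet when $(N+1)\delta>\tau+t$. Therefore $\cP_\omega(x)$ does not depend on $N$, and the sections of finite $b_0$-growth form the space $\bigoplus_\omega\cP_\omega(x)$. Among them, $\cP_\omega(x)$ consists of those whose jets of all orders have weight $\omega$. This description shows that weights add under multiplication and that
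\[
\al(b)^*\cP_\omega(\al(b)x)=\cP_\omega(x)\qquad\text{for all }b\in\ZZ^k.
\]
Consequently the elements of $\cP_\omega(y)$ have $b$-growth at most $-\omega(b)$ for \emph{every} $b$ with $\chi(b)<0$. Looking at their jets at another point of the leaf, we get
\begin{equation}\label{eq:base}
\cP_\omega(y)\subset\bigoplus_{\omega'\preceq\omega}\cP_{\omega'}(x),\qquad y\in W(x).
\end{equation}

\emph{Step 2: the charts.}
For each weight $\lambda$ of $E^\chi$, choose a basis of $E_\lambda^*(x)$ adapted to the dual flag, whose blocks project to orthonormal bases of the quotients. Lift it to functions in $\cP_\lambda(x)$ with these differentials at $x$. These functions vanish at $x$, since $\lambda\neq0$. Order the blocks by $\prec$, and within one weight by the dual flag, starting from its smallest member. This defines $z^x$.

Define $\eta^x$ in the same way, using bases of the spaces $B_w^*(x)$, sections in $\cP_w(x)$ with these values at $x$, and a fixed order of the weights of $B$ which extends $\prec$. The charts obtained in this way are the admissible ones. Locally they can be chosen continuously.

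The jets of the monomials in $z^x$, multiplied by the components of $\eta^x$ when $F=B^*$, give a basis of each jet space. Hence $\cP_\omega(x)$ is spanned by the monomials of weight $\omega$.

\emph{Step 3: the transition maps.}
Let $y\in W(x)$. By \eqref{eq:base}, if $\lambda'\prec\lambda$, then the differential of a function in $\cP_{\lambda'}(y)$ vanishes on $E_\lambda(x)$. A function $\varphi\in\cP_\lambda(y)$ with $d_y\varphi=0$ is a polynomial in such functions. Therefore
\[
L_{yx}:\ d_y\varphi|_{E_\lambda}\longmapsto d_x\varphi|_{E_\lambda},\qquad\varphi\in\cP_\lambda(y),
\]
is a well defined linear map $E^*_\lambda(y)\to E^*_\lambda(x)$. These maps are equivariant. They are H\"older close to the identity for nearby points of a leaf, because $E_\lambda$ is H\"older and the lifts can be chosen with uniform $C^2$ bounds. By Lemma \ref{lem:hol}, applied to $g$, they preserve the dual flag and its quotient metrics. The same holds for the maps $\varphi(y)|_{B_w}\mapsto\varphi(x)|_{B_w}$, where $\varphi\in\cP_w(y)$ is a section of $B^*$.

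Now let $y\in W(\al(b)x)$. The components of $z_i^y\circ\al(b)$ belong to $\cP_{\lambda_i}(\al(-b)y)$. Expand them in monomials at $x$, using \eqref{eq:base}. The linear terms of weight $\lambda_i$ are given by the composition of $D\al(b)^*$ with one of the maps $L$. They are therefore block triangular, with diagonal block $e^{\lambda_i(b)}O_i$. All other monomials involve only coordinates of weight $\prec\lambda_i$. This is \eqref{eq:z}, and \eqref{eq:eta} is obtained in the same way. The weights bound the degrees.

\emph{Step 4: the charts are global.}
Use finitely many continuous local families of charts covering $M$. On a ball of uniform size around $x$, the map $z^x$ is a diffeomorphism whose image contains a ball of uniform size, and $\eta^x$ is a trivialization. By \eqref{eq:z},
\[
z^{g^nx}\circ g^n=\Phi_n\circ z^x,
\]
where $\Phi_n$ is a triangular polynomial automorphism. Since $g$ contracts $W$, it follows that $z^x$ is an injective local diffeomorphism on the whole leaf. The coefficients of $\Phi_n$ tend to zero by \eqref{eq:growth} applied to jets, so $z^x$ is also surjective. In the same way \eqref{eq:eta} shows that $\eta^x$ is a trivialization over the whole leaf. Any other admissible chart at $x$ differs from this one by an invertible triangular transformation.
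\end{proof}

\section{Proof of Theorem \ref{thm:reg}}

In section \ref{sec:layer} we treat a single conformal layer. This is the only place where the higher rank and (I) are used. In section \ref{sec:ind} we reduce the general case to it.

\subsection{One conformal layer}\label{sec:layer}
Fix $m,l,N$, and let $\Pol_N$ be the space of polynomial maps $\RR^m\to\RR^l$ of degree at most $N$. For continuous maps $\psi,\psi':\RR^m\to\RR^l$, write $\psi\sim\psi'$ if
\[
\psi'(v)=O'\psi(Ov)+P(v)
\]
for some orthogonal $O,O'$ and some $P\in\Pol_N$.

\begin{lemma}\label{lem:layer}
Let $\lambda$ be a weight of $TM$, and let $\omega\ne(N+1)\lambda$ be a linear functional. Suppose that each $x\in M$ is assigned a continuous map $\psi^x:\RR^m\to\RR^l$, defined up to $\sim$. Suppose that representatives can locally be chosen continuously in $x$, uniformly on compact sets, and that
\begin{itemize}
\item[(A)] $\psi^{\al(b)x}(e^{\lambda(b)}\,\cdot\,)\sim e^{\omega(b)}\psi^x$ for all $b$ and $x$;
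\item[(B)] for all $x$ and $v_0\in\RR^m$ there is $y\in M$ with $\psi^y\sim\psi^x(v_0+\cdot\,)$.
\end{itemize}
Then $\psi^x\in\Pol_N$ for all $x$.
\end{lemma}

\begin{proof}
Suppose first that $\omega$ is not a multiple of $\lambda$. Choose $b$ with $\omega(b)<0<\lambda(b)$. Let $\rho_R(x)$ be the distance from $\psi^x$ to $\Pol_N$ in the supremum norm on the ball of radius $R$. This is a continuous function on $M$. By (A),
\[
\rho_R(\al(b)x)\le\rho_{e^{\lambda(b)}R}(\al(b)x)=e^{\omega(b)}\rho_R(x).
\]
Taking the supremum over $x$ gives $\rho_R=0$ for every $R$.

Now let $\omega=c\lambda$. Let $\mathcal Y$ be the space of $\sim$-classes. It is the quotient of the Fr\'echet space $C^0(\RR^m,\RR^l)/\Pol_N$ by the compact group $O(m)\times O(l)$, so it is metrizable. The formula $S_t\psi=e^{ct}\psi(e^{-t}\,\cdot\,)$ defines a continuous flow on $\mathcal Y$. The map $\Psi(x)=[\psi^x]$ is continuous, and (A) says that
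\begin{equation}\label{eq:Psi}
\Psi\circ\al(b)=S_{\lambda(b)}\circ\Psi .
\end{equation}

We claim that $\Psi$ is constant. If $\lambda(\ZZ^k)$ is cyclic, this follows from (I), because $\Psi$ is invariant under $\ker\lambda\cap\ZZ^k$. Suppose that $\lambda(\ZZ^k)$ is dense, and let $x$ be a periodic point of $f$. Its stabilizer has finite index in $\ZZ^k$, so $\Psi(x)$ is fixed by $S_t$ for a dense set of $t$, and hence for all $t$. Periodic points are dense. Thus the flow fixes all of $\Psi(M)$, and \eqref{eq:Psi} gives $\Psi\circ f=\Psi$. Since $f$ is transitive, the claim follows.

Fix $x$ and put $\psi=\psi^x$. Consider the Lie group of transformations
\[
(v,u)\mapsto(\iota(v),\,Ou+P(v))
\]
of $\RR^m\times\RR^l$, where $\iota$ is a Euclidean isometry, $O\in O(l)$ and $P\in\Pol_N$. Let $K$ be the subgroup which preserves the graph of $\psi$. It is closed, so it is a Lie group. By (B) and the claim, $\psi(v_0+\cdot\,)\sim\psi$ for every $v_0$. Hence $K$ acts transitively on $\RR^m$. The orbit map of the origin is then a submersion, and it has smooth local sections $v\mapsto(\iota_v,O_v,P_v)$. Since
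\[
\psi(v)=O_v\psi(0)+P_v(0),
\]
the map $\psi$ is smooth.

The norm $\|D^{N+1}\psi(0)\|$ depends only on the class of $\psi$. Call it $\beta$. Since $\psi(v_0+\cdot\,)\sim\psi$, we have $\|D^{N+1}\psi(v_0)\|=\beta$ for all $v_0$. Equation \eqref{eq:Psi} with $b=a_0$ gives $\beta=e^{(c-N-1)\lambda(a_0)}\beta$. As $c\ne N+1$ and $\lambda(a_0)\neq0$, we get $\beta=0$.
\end{proof}

\subsection{Induction over the layers}\label{sec:ind}
Let $T$ be a continuous invariant section of $B$, and fix $W=W^\chi$. In an admissible chart at $x$, the section is a continuous map
\[
T^x=(T_1^x,\dots,T_p^x)=\eta^x\circ T\circ(z^x)^{-1}.
\]
We say that a family of maps, indexed by the charts, is \emph{polynomial in} some of the variables if it is a polynomial in them for all values of the other variables, with one bound on the degree for the whole family.

\begin{prop}\label{prop:poly}
The family $T^x$ is polynomial in $z=(z_1,\dots,z_q)$.
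\end{prop}

\begin{proof}
There are three nested inductions.

\emph{First induction: the component.} Assume that $T^x_1,\dots,T^x_{j-1}$ are polynomial in $z$, and put $\varphi^x=T_j^x$. For $y\in W(\al(b)x)$, let $\Phi=z^y\circ\al(b)\circ(z^x)^{-1}$ be the triangular map \eqref{eq:z}. By \eqref{eq:eta} and the invariance of $T$,
\begin{equation}\label{eq:phi}
\varphi^y\circ\Phi=e^{w_j(b)}O'_j\varphi^x+(\text{a polynomial of bounded degree}).
\end{equation}
We must show that $\varphi^x$ is polynomial in $z$.

\emph{Second induction: the layer.} Write $z=(z',v,z'')$, where $z'=(z_1,\dots,z_{i-1})$, $v=z_i$ and $z''=(z_{i+1},\dots,z_q)$. Assume that $\varphi^x$ is polynomial in $z''$. This is vacuous for $i=q$. We show that it is polynomial in $(v,z'')$.

Expand
\[
\varphi^x(z',v,z'')=\sum_\kappa\varphi^x_\kappa(z',v)[z''] .
\]
The sum runs over finitely many multi-degrees $\kappa=(\kappa_{i+1},\dots,\kappa_q)$. The coefficient $\varphi_\kappa^x(z',v)$ lies in the space $V_\kappa$ of polynomial maps into $\RR^{l_j}$ which are homogeneous of degree $\kappa_s$ in each block $z_s$. Give $V_\kappa$ a Euclidean metric invariant under $O(l_j)\times\prod_{s>i}O(m_s)$. The coefficients can be recovered by interpolation at finitely many values of $z''$. So they are continuous in $(z',v)$ and in the chart.

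\emph{Third induction: the multi-degree.} Order the multi-degrees lexicographically, comparing $\kappa_q$ first, then $\kappa_{q-1}$, and so on. Assume that $\varphi^x_{\kappa'}$ is polynomial in $v$ for all $\kappa'>\kappa$. We prove the same for $\varphi_\kappa^x$.

By triangularity, the first $i$ blocks of $\Phi(z',v,z'')$ have the form
\[
\big(\Phi'(z'),\ e^{\lambda_i(b)}O_iv+P_i(z')\big).
\]
For fixed $z'$ this is an affine function of $v$. Substitute the remaining blocks $e^{\lambda_s(b)}O_sz_s+P_s(z_1,\dots,z_{s-1})$, $s>i$, into an element of $V_{\kappa'}$. The result is the composition of that element with the linear map $(e^{\lambda_s(b)}O_s)_{s>i}$, plus terms of strictly smaller multi-degree whose coefficients are polynomials in $(z',v)$.

Compare the terms of multi-degree $\kappa$ in \eqref{eq:phi}. Those which come from $\varphi^y_{\kappa'}$ with $\kappa'>\kappa$ are polynomial in $v$. We obtain
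\begin{equation}\label{eq:kappa}
\varphi^y_\kappa\big(\Phi'(z'),\,e^{\lambda_i(b)}O_iv+P_i(z')\big)=e^{\omega(b)}O''\varphi^x_\kappa(z',v)+R_{z'}(v),
\end{equation}
where $\omega=w_j-\sum_{s>i}\kappa_s\lambda_s$, the map $O''$ is orthogonal on $V_\kappa$, and $R_{z'}$ is a polynomial of degree at most a constant $N$. Increasing $N$, we may assume that $\omega\ne(N+1)\lambda_i$.

Put $\psi^x(v)=\varphi_\kappa^x(0,v)$. Take $y=\al(b)x$ and $z'=0$ in \eqref{eq:kappa}. Then $\Phi(0)=0$, and we get condition (A) of Lemma \ref{lem:layer} with $\lambda=\lambda_i$. The case $b=0$ shows that the class of $\psi^x$ does not depend on the chart at $x$.

Next take $b=0$, and let $y\in W(x)$ be the point with coordinates $(z',v_0,0)$. Since $z^y(y)=0$, we have $\Phi'(z')=0$ and $P_i(z')=-O_iv_0$. So \eqref{eq:kappa} gives
\begin{equation}\label{eq:slide}
\psi^y\sim\varphi^x_\kappa(z',v_0+\cdot\,).
\end{equation}
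For $z'=0$ this is condition (B). Lemma \ref{lem:layer} now shows that every $\psi^y$ belongs to $\Pol_N$. By \eqref{eq:slide}, so does $\varphi_\kappa^x(z',\cdot\,)$ for every $z'$. This completes the three inductions.
\end{proof}

\subsection{End of the proof}
By Proposition \ref{prop:poly}, $T^x$ is a polynomial of bounded degree. Its coefficients are continuous along any continuous family of charts, because $T$ is continuous. By Proposition \ref{prop:nf}(1), $T$ is uniformly smooth along each coarse Lyapunov foliation.

Choose a generic plane in $\RR^k$ through $a_0$. List the coarse Lyapunov distributions inside the stable distribution of $f$ as $E^{\chi_1},\dots,E^{\chi_s}$, in the angular order of the restrictions of the $\chi_i$ to this plane. For each $i$ there is an Anosov element which contracts $E^{\chi_1},\dots,E^{\chi_i}$ and expands $E^{\chi_{i+1}},\dots,E^{\chi_s}$. Hence $E^{\chi_1}\oplus\dots\oplus E^{\chi_i}$ is tangent to a foliation with uniformly smooth leaves.

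Apply Theorem \ref{thm:J} inside these leaves for $i=2,\dots,s$. It follows that $T$ is uniformly smooth along the stable foliation of $f$. The same holds for the unstable foliation. One more application of Theorem \ref{thm:J} shows that $T$ is smooth. \qed

\section{A smooth invariant connection and proof of Theorem \ref{thm:rigid}}

The bundle $\End(TM)$ is a smooth $\al$-bundle in H\"older standard form. The projections of the splitting $TM=\bigoplus E_\lambda$ are continuous invariant sections of it. By Theorem \ref{thm:reg}, every $E_\lambda$ is smooth. In particular the stable and unstable distributions of $f$ are smooth.

Choose a smooth connection $\nabla^0$ on $TM$ which preserves each $E_\lambda$. The continuous connections with this property are the $\nabla^0+S$, where $S$ is a continuous section of the smooth $\al$-bundle
\[
\mathcal D=T^*M\otimes\bigoplus_\lambda\End(E_\lambda).
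\]
This bundle is in H\"older standard form. Its weights are the negatives of the weights of $TM$, so none of them vanishes at $a_0$. By \eqref{eq:growth}, the operator $f_*-\mathrm{Id}$ is invertible on continuous sections of $\mathcal D$. Hence there is a unique continuous $S$ for which $\nabla=\nabla^0+S$ is $f$-invariant. By uniqueness, $\nabla$ is $\al$-invariant.

Let $\al$ act on $B=\RR\oplus\mathcal D$ by
\[
b\cdot(t,u)=\big(t,\ \al(b)_*u+t\,(\al(b)_*\nabla^0-\nabla^0)\big).
\]
This is a smooth $\al$-bundle. It is an extension of the trivial bundle by $\mathcal D$, so it is in H\"older standard form. The invariance of $\nabla$ means that the section $(1,S)$ is invariant. By Theorem \ref{thm:reg}, $S$ is smooth.

Thus $f$ is transitive, has smooth stable and unstable distributions, and preserves a smooth connection. By Theorem \ref{thm:BL} it is smoothly conjugate to a hyperbolic affine map of an infranilmanifold. Every homeomorphism commuting with such a map is affine (see \cite[Section 2]{KS06} and the references there). So the same conjugacy makes the whole action affine. \qed

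\appendix

\section{On the hypothesis of constant exponents}\label{app}

Can a transitive Anosov diffeomorphism fix a nonzero class in first cohomology? Hirsch \cite{Hi} showed that it cannot if the infinite cyclic covers of the manifold have finite dimensional rational homology. To our knowledge the general question is open. The following proposition shows that Theorem \ref{thm:main}, without its hypothesis on exponents, would answer it. The construction is a discrete time version of Vinhage's counterexample for $\RR^2$ actions \cite{Vi}.

\begin{prop}
Suppose that a smooth transitive Anosov diffeomorphism of a closed connected manifold $Y$ fixes a nonzero class in $H^1(Y;\ZZ)$. Then there is a smooth $\ZZ^2$ action on a closed manifold which has a transitive Anosov element, has no continuous rank one factor, and is not smoothly conjugate to an affine action.
\end{prop}

\begin{proof}
Let $\hat Y$ be the connected infinite cyclic cover defined by the class. Let $\theta$ generate its deck group, and let $F$ be a lift of the diffeomorphism. Then $F$ commutes with $\theta$. Choose a smooth function $h$ on $\hat Y$ with $h\circ\theta=h+1$, and a constant $C>0$ with $|h\circ F-h|\le C$. If $F^ny=\theta^my$ with $n\geq1$, put $r(y)=m/n\in[-C,C]$.

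The numbers $r(y)$ are not all equal. Otherwise Liv\v sic's theorem would give a H\"older function $u$ on $Y$ with $(h-u)\circ F=h-u+r$. Then $h-u$ would be constant on stable and unstable leaves, hence constant, which is absurd. By specification, for any given number, the points $y$ for which $r(y)$ is defined and differs from that number are dense.

Fix an integer $N>3C$. Let $\Lambda$ be the group of diffeomorphisms of $\hat Y\times\hat Y$ generated by $\gamma_1=(\theta^N,F)$ and $\gamma_2=(F,\theta^N)$. The element $\gamma_1^p\gamma_2^q$ changes the vector $(h(y_1),h(y_2))$ by at least $(N-C)\max(|p|,|q|)$ in the supremum norm. So $\Lambda$ acts freely and properly. If some $|h(y_i)|>N$, then one of $\gamma_i^{\pm1}$ decreases $|h(y_1)|+|h(y_2)|$ by at least $N-C$. So $M=(\hat Y\times\hat Y)/\Lambda$ is compact. Let $\al(a,b)$ be induced on $M$ by $(F^a,F^b)$.

Fix a compact set which meets every $\Lambda$-orbit. The image of any of its points under $(F^n,F^n)$ is brought back to it by some $\gamma_1^p\gamma_2^q$ with $|p|,|q|\le |n|/2+O(1)$. The composition is $(F^{n+q},F^{n+p})$, up to deck transformations. Hence $\al(1,1)$ is Anosov.

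Let $x\in M$ be the image of $(y_1,y_2)$, where $r_i=r(y_i)$ are defined. For sufficiently divisible integers $s,t$, the map
\begin{equation}\label{eq:fix}
(F^s\theta^{-r_1s},\ F^t\theta^{-r_2t})
\end{equation}
fixes $(y_1,y_2)$ and induces $\al(s+r_2t/N,\ t+r_1s/N)$ on $M$. Thus $x$ has a finite orbit. Such points are dense, so $\al(1,1)$ is transitive. The Lyapunov hyperplanes at $x$ are spanned by $(r_2/N,1)$ and $(1,r_1/N)$. They depend on $x$, so $\al$ is not smoothly conjugate to an affine action.

Finally, let $\varphi$ be a continuous function invariant under $\al(c)$ for some $c\ne0$, and lift it to $\hat Y\times\hat Y$. The requirement that $c$ lie on neither hyperplane excludes at most one value of each $r_i$. So it holds for a dense set of points $(y_1,y_2)$. At such a point, a multiple of $c$ is induced by a map \eqref{eq:fix} with $s,t\ne0$. This map has a hyperbolic fixed point at $(y_1,y_2)$ and preserves $\varphi$. Hence $\varphi$ is constant on $W^*(y_1)\times\{y_2\}$ and on $\{y_1\}\times W^*(y_2)$, for $*=s,u$. By density and continuity the same holds at every point, so $\varphi$ is constant.
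\end{proof}

\begin{thebibliography}{DSVX}

\bibitem[BL]{BL} Y. Benoist, F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993), 285--308.

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[BM]{BM} M. Brin, A. Manning, \emph{Anosov diffeomorphisms with pinched spectrum}, in Lecture Notes in Math. 898, Springer, 1981.

\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage, D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[DX]{DX} D. Damjanovi\'c, D. Xu, \emph{On classification of higher rank Anosov actions on compact manifold}, Israel J. Math. 238 (2020); arXiv:1801.04904.

\bibitem[DG]{DG} J. DeWitt, A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).

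\bibitem[FKS]{FKS} D. Fisher, B. Kalinin, R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J. F. Davis, J. Amer. Math. Soc. 26 (2013).

\bibitem[GK]{GK} M. Guysinsky, A. Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. 5 (1998).

\bibitem[Hi]{Hi} M. Hirsch, \emph{Anosov maps, polycyclic groups and homology}, Topology 10 (1971).

\bibitem[Jo]{Jo} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KK]{KK} B. Kalinin, A. Katok, \emph{Invariant measures for actions of higher rank abelian groups}, in Proc. Sympos. Pure Math. 69, Amer. Math. Soc., 2001.

\bibitem[KS06]{KS06} B. Kalinin, V. Sadovskaya, \emph{Global rigidity for totally nonsymplectic Anosov $\ZZ^k$ actions}, Geom. Topol. 10 (2006).

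\bibitem[KS07]{KS07} B. Kalinin, V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\ZZ^k$ actions}, Michigan Math. J. 55 (2007).

\bibitem[KS13]{KS13} B. Kalinin, V. Sadovskaya, \emph{Cocycles with one exponent over partially hyperbolic systems}, Geom. Dedicata 167 (2013).

\bibitem[KS16]{KS16} B. Kalinin, V. Sadovskaya, \emph{Normal forms on contracting foliations: smoothness and homogeneous structure}, Geom. Dedicata 183 (2016).

\bibitem[KalSp]{KalSp} B. Kalinin, R. Spatzier, \emph{On the classification of Cartan actions}, Geom. Funct. Anal. 17 (2007).

\bibitem[KatSp]{KatSp} A. Katok, R. Spatzier, \emph{Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions}, Proc. Steklov Inst. Math. 216 (1997).

\bibitem[LM]{LM} H. Lee, A. Maldonado, \emph{On the classification of volume-preserving Anosov actions by higher-rank lattices}, arXiv:2611.36597.

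\bibitem[RHW]{RHW} F. Rodriguez Hertz, Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014).

\bibitem[SV]{SV} R. Spatzier, K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Vi]{Vi} K. Vinhage, \emph{Instability for rank one factors of product actions}, 2025.

\end{thebibliography}

\end{document}
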